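# Dispersive Shock Waves of the Granular Chain Beyond the KdV Time Scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a precompressed granular crystal, or more generally a Fermi-Pasta-Ulam-Tsingou lattice with a quadratic nonlinearity, subject to a velocity shock of small size $c$. The resulting dispersive shock wave is usually approximated by the Gurevich-Pitaevskii solution of the Korteweg-de Vries (KdV) equation. We prove that this approximation is correct in mean square, oscillations included and up to a phase shift, for all times $c^{-3/2-\eta}\le t\le c^{-5/2+\eta}$, with $\eta>0$ arbitrarily small. The KdV time scale is $c^{-3/2}$, and the longer interval allows nearly $1/c$ oscillations to form. We first use a sum rule of the Toda lattice to show that the non-integrable chain stays close to smooth long waves. We then derive modulation equations and identify their solution through a variational property of cnoidal waves. We close with some open problems.

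## 1. Introduction

Nonlinear lattices describe media ranging from optical waveguide arrays to mechanical metamaterials. Granular crystals are among the most accessible examples, since they can be driven from a boundary and measured bead by bead [1, 3]. Their solitary waves and breathers are supported by an extensive mathematical theory. Much less has been proved about the dispersive shock wave (DSW), the expanding wave train that forms when one end of the chain is pushed at constant speed [4].

The review of Chong and Kevrekidis [1] and the companion study [2] describe the DSW of the precompressed chain through two integrable models, the KdV equation and the Toda lattice. For a shock of size $c$ they predict a modulated cnoidal wave [5, 6] with edge speeds $1-c$ and $1+\frac23c$, to leading order. Their simulations agree well with this prediction, as do recent ones in two dimensions [7], but no error bound is given. One difficulty is that step data are neither long waves nor of finite energy. A second is that the cnoidal wave emerges only after many KdV time units.

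For the integrable models themselves, the DSW has been obtained by inverse scattering [8, 9]. For non-integrable Fermi-Pasta-Ulam-Tsingou (FPUT) lattices, the KdV approximation was justified in [10]. Later works treat logarithmically longer times, rough data, and nonzero limits at infinity in the modified KdV regime [11–14]. To our knowledge, these approximation theorems reach at most a logarithmic multiple of the KdV time. Longer times are accessible near solitary waves [15]. The Toda integrals are also known to vary slowly along the FPUT flow [16, 17]; see [18] for the corresponding normal forms. None of these results describes the profile of a DSW. Here we establish that profile for the exact step data of [1, 2], on times that exceed the KdV time by almost a factor $1/c$.

The proof borrows several tools:

- relative energy [19] and Kato's smoothing identity [20];
- the sum rule of Killip and Simon [21], whose gradient we use in the manner of the Deift-Trubowitz trace formula [22];
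- short-time Strichartz estimates [23];
- the equilibrium measure of Lax and Levermore [24], which also appears in the theory of soliton condensates [25];
- the spectral theory of stationary potentials [26–28].

Section 2 states the result and Section 3 treats the energy. Sections 4 and 5 contain the main long-time estimate. The modulation equations are derived in Section 6 and solved in Section 7. Section 8 lists some open problems.

## 2. Model Equations and Main Result

Consider identical beads with contact exponent $p>1$ and precompression $\delta_0>0$. We measure displacements $u_n$ in units of $\delta_0/(p-1)$ and scale the sound speed to one. The strain $y_n=u_n-u_{n+1}$ and velocity $v_n=\dot u_n$ obey

$$\dot y_n=v_n-v_{n+1},\qquad \dot v_n=F(y_{n-1})-F(y_n),\tag{1}$$

with $F(y)=\frac{p-1}{p}\big([1+\frac{y}{p-1}]_+^p-1\big)$. We use only that $F$ is smooth near $0$, with $F(0)=0$ and $F'(0)=F''(0)=1$. Any smooth FPUT force with positive stiffness and a nonzero quadratic term can be scaled to this form. The velocity shock, which is equivalent to the piston problem, is

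$$y_n(0)=0,\qquad v_n(0)=-2c\,\mathrm{sign}(n).\tag{2}$$

By symmetry it suffices to describe $n\ge0$.

Put $\epsilon=2\sqrt c$. The ansatz $y_n=2cY(X,T)$, with $X=\epsilon(n-t)$ and $T=\epsilon^3t/24$, formally gives $Y_T+6YY_X+Y_{XXX}=0$ with step data $Y^0=1_{X<0}$. The Gurevich-Pitaevskii solution is built from

$$Y_m(X)=m-1+2\,\mathrm{dn}^2(X;m),\qquad \xi(m)=2(1+m)-\frac{4m(1-m)\mathsf K(m)}{\mathsf E(m)-(1-m)\mathsf K(m)},\tag{3}$$

where $\mathsf K,\mathsf E$ are the complete elliptic integrals. The function $\xi(m)$ increases from $-6$ to $4$ on $0<m<1$. We write $Y^{\xi}=Y_{m(\xi)}$ for $-6<\xi<4$, with $Y^\xi\equiv1$ for $\xi\le-6$ and $Y^\xi\equiv0$ for $\xi\ge4$. (The symbol $Y^0$ is reserved for the step.)

We need two classical facts [5, 6]. First, $-\partial_X^2-Y_m$ has spectrum $\Sigma_m=[-1,-m]\cup[0,\infty)$. Second, the period averages $\langle\cdot\rangle$ of $Y^{\xi/\tau}$ solve, in the sense of distributions and with the step as initial datum,

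$$\partial_\tau\langle Y\rangle+3\partial_\xi\langle Y^2\rangle=0,\qquad \partial_\tau\langle Y^2\rangle+\partial_\xi\langle4Y^3-3Y_X^2\rangle=0.\tag{4}$$

**Theorem 1.** *Fix $0<\eta<1/2$ and $\ell>0$. For small $c>0$, the solution of (1)–(2) exists for $0\le t\le c^{-5/2+\eta}$, and $|y_n|\le Cc^{1/4}$ there, so the beads stay in contact. Divide $n\ge0$ into consecutive cells $I$ of $\lceil\ell/\sqrt c\,\rceil$ sites with first site $n_I$. There are phases $\Theta_I(t)$ such that the profile*

$$y_n^{\rm GP}(t)=2c\,Y^{\xi_I}\big(2\sqrt c\,n+\Theta_I(t)\big),\qquad \xi_I=\frac{6(n_I-t)}{ct},\qquad n\in I,$$

*satisfies*

$$\lim_{c\to0}\ \sup_{c^{-3/2-\eta}\le t\le c^{-5/2+\eta}}\ \frac1{c^3t}\sum_{n\ge0}\Big(|y_n-y_n^{\rm GP}|^2+|v_n+2c-y_n^{\rm GP}|^2\Big)=0.$$

The oscillations have amplitude of order $c$ and occupy of order $ct$ sites, so $c^3t$ is the size of their energy. Thus the relative error tends to zero. In this sense the strain equals $2c$ for $n/t<1-c$, vanishes for $n/t>1+\frac23c$, and is the predicted cnoidal wave in between. A cell can hold any fixed number of oscillations, and $\Theta_I$ plays the role of the phase fitted numerically in [1, 2].

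## 3. Energy Balance

It suffices to consider a sequence $\epsilon\to0$ with final times $\epsilon^{-3-\eta}\le t_*\le\epsilon^{-5+\eta}$, and we may pass to subsequences. Set

$$W=\epsilon^2t_*/24,\qquad \mathcal E_*=\epsilon^4W=\tfrac83c^3t_*.$$

Then $\epsilon W\ge\epsilon^{-\eta}/24$ and $\epsilon^{3-\eta}/24\le\mathcal E_*\le\epsilon$. Constants $C$ do not depend on $\epsilon$ or $t_*$. We write $\|\cdot\|$ for the $\ell^2$ norm and $\nabla w_n=w_{n+1}-w_n$.

Let $\bar Y$ be smooth, decrease from $1$ to $0$ within $[-1,1]$, and satisfy $\bar Y(\xi)+\bar Y(-\xi)=1$. Define a solution of the continuum wave equation by

$$\bar y+\bar v=\epsilon^2\Big[\bar Y\Big(\frac{n-t}W\Big)-\frac12\Big],\qquad \bar y-\bar v=\epsilon^2\Big[\bar Y\Big(-\frac{n+t}W\Big)-\frac12\Big],$$

and sample it as $\bar y_n=\bar y(n+\frac12,t)$ and $\bar v_n=\bar v(n,t)$. Put $z=y-\bar y$ and $q=v-\bar v$.

**Lemma 2.** *For $t\le t_*$ we have $\|z\|^2+\|q\|^2\le C\mathcal E_*$. Moreover, for each fixed $\Xi$,*

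$$\int_0^{t_*}\sum_{|n-t|\le\Xi W}(z_n-q_{n+1})^2\,dt=o(t_*\mathcal E_*).\tag{5}$$

*Proof.* Let $\phi_n=F(y_n)-F(\bar y_n)$ and $e_n=\frac12q_n^2+\int_{\bar y_n}^{y_n}(F(s)-F(\bar y_n))\,ds$. Then

$$\dot e_n=\phi_{n-1}q_n-\phi_nq_{n+1}+s_n,\tag{6}$$

$$s_n=\dot{\bar y}_n\big(\phi_n-F'(\bar y_n)z_n\big)-q_n\big(\dot{\bar v}_n-F(\bar y_{n-1})+F(\bar y_n)\big)-\phi_n\big(\dot{\bar y}_n+\nabla\bar v_n\big).$$

The source $s_n$ is supported on $O(W)$ sites. While $\|z\|_\infty=o(1)$, Taylor expansion and $\epsilon W\to\infty$ give

$$s_n=\tfrac12z_n^2\,\partial_t\bar y-q_n\,\bar y\,\partial_n\bar y+o(\epsilon^2/W)\,(z_n^2+q_n^2+\epsilon^4).\tag{7}$$

Hence $\mathcal E=\sum e_n$ satisfies $|\dot{\mathcal E}|\le\sum|s_n|\le C(\mathcal E+\mathcal E_*)/t_*$, with $\mathcal E(0)\le C\mathcal E_*$. Gronwall's inequality gives the first claim. It also gives $\|y\|_\infty\le C\epsilon^{1/2}$, which justifies the expansion and proves existence.

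For (5), multiply (6) by $\chi((n-t)/W)$ and sum. Here $\chi'\ge0$ is compactly supported and equals $1$ on $[-\Xi,\Xi]$. We have

$$\phi_nq_{n+1}-e_n=-\tfrac12(z_n-q_{n+1})^2+\tfrac12\nabla(q^2)_n+O(\epsilon^{1/2})(z_n^2+q_{n+1}^2).$$

So the left side of (5) is at most $C\mathcal E_*\big(W+t_*/W+\epsilon^{1/2}t_*\big)$. ∎

In Sections 4–6 we work on a ring of odd length $\Lambda\approx C_0t_*$, with data (2) for $|n|<\Lambda/2$. This adds a second jump, which we smooth in the same way in $(\bar y,\bar v)$. The energy bound of Lemma 2 holds with the same proof. Gronwall's inequality with weight $e^{-|n|}$ shows that, for $C_0$ large, the ring and the infinite chain differ by $O(e^{-t_*})$ on $|n|\le\Lambda/4$. Norms on the ring are taken over one period.

## 4. A Sum Rule for the Toda Operator

We fix the parameters

$$\delta=\frac\eta{20},\quad j_*=\Big\lceil\frac9\eta\Big\rceil,\quad\theta=\frac\delta{2j_*},\quad k_0=\Big\lceil\frac{200}\theta\Big\rceil,\qquad\sigma=\epsilon^\theta,\quad N=\epsilon^{1-\delta},\quad\mu_0=\epsilon^{1-2\delta}.$$

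Let $a_n=e^{y_n/2}$, and describe a configuration by $x=(a_n-1,v_n)_n$. Its Toda operator on $\ell^2(\mathbb Z)$ is

$$(L\psi)_n=a_n\psi_{n+1}+a_{n-1}\psi_{n-1}+v_n\psi_n,$$

and $L_0$ corresponds to $x=0$. For periodic operators, $\mathrm{Tr}$ is the sum of the diagonal over one period. Equivalently, it is the average of the traces of the $\Lambda\times\Lambda$ Bloch matrices.

Set $R(y)=F(y)-e^y+1=O(y^3)$ and $R_n=R(y_n)$. Eq. (1) becomes

$$\dot L=[B,L]+\mathrm{diag}(R_{n-1}-R_n),\tag{8}$$

where the only nonzero entries of $B$ are $B_{n+1,n}=-B_{n,n+1}=a_n/2$.

The Lyapunov exponent of $L$ is nonnegative and is given by the Thouless formula $\Lambda\gamma(E)=\mathrm{Tr}\log|E-L|-\sum\log a_n$. Integrating against a semicircle gives the sum rule of [21] in periodic form:

$$\frac\Lambda\pi\int_{-2\alpha}^{2\alpha}\sqrt{4\alpha^2-E^2}\,\gamma(E)\,dE=\sum_n\Big[\frac{v_n^2}2+a_n^2-\alpha^2-2\alpha^2\log\frac{a_n}\alpha\Big]-\mathrm{Tr}\,f_\alpha(L),\tag{9}$$

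where $f_\alpha(\lambda)=\int_0^{|\lambda|}\sqrt{(s^2-4\alpha^2)_+}\,ds$.

Given a scale $\epsilon\le M\le N$, average (9) over $\alpha$. As the weight we use a fixed smooth probability density, rescaled to the interval $M^2\le2-2\alpha\le2M^2$. Let $P(x)$, $\bar f$ and $A=1+O(M^2)$ be the averages of the explicit sum, of $f_\alpha$ and of $\alpha^2$.

Define the even function $f$ by $f(0)=0$ and $f''=\chi\bar f''$. The cutoff $0\le\chi\le1$ equals $1$ for $|\lambda|\le2+M^2$ and vanishes for $|\lambda|\ge2+2M^2$. Then $f$ is convex, $f\le\bar f$, and $f=0$ for $|\lambda|\le2-2M^2$. Also $|f^{(k)}|\le C_kM^{3-2k}$ for $k\ge1$. Our basic functional is

$$\mathcal R_M(x)=P(x)-\mathrm{Tr}\,f(L)\ \ge0.$$

It is conserved by the Toda flow.

The function $\mathrm{Tr}f(L)$ is convex in $x$. The Hessian of $P$ is at least the identity, and it is bounded for $\|x\|_\infty\le\frac12$. Hence, in that region,

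$$0\le\mathcal R_M(x+h)\le\mathcal R_M(x)+\langle\partial\mathcal R_M(x),h\rangle+C\|h\|^2.$$

Take for $h$ a small negative multiple of the gradient, whose entries are bounded. For $\|x\|_\infty,\|\tilde x\|_\infty\le\frac14$ this yields

$$\|\partial\mathcal R_M(x)\|^2\le C\mathcal R_M(x),\qquad\mathcal R_M(\tilde x)\le C\mathcal R_M(x)+C\|\tilde x-x\|^2.\tag{10}$$

The next two lemmas show that $\mathcal R_M$ measures the distance from long waves of scale $M$.

**Lemma 3.** *If $\|x\|_\infty\le\frac14$, there is $x'$ with*

$$\|\nabla^kx'\|_\infty\le CM^{2+k}\quad(0\le k\le k_0),\qquad\|x-x'\|^2\le C|\log M|\,\mathcal R_M(x).$$

*Proof.* Let $\mathcal Tx$ minimize $P$ minus the linearization of $\mathrm{Tr}f(L)$ at $x$. Its components $\hat a,\hat v$ solve

$$\hat v_n=f'(L)_{nn},\qquad\hat a_n-A/\hat a_n=f'(L)_{n,n+1}.\tag{11}$$

Convexity gives $\mathcal R_M(\mathcal Tx)\le\mathcal R_M(x)-\frac12\|\mathcal Tx-x\|^2$. Therefore $\|\mathcal T^jx-x\|^2\le2j\,\mathcal R_M(x)$.

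Write $f'(\lambda)=f_+(\lambda)-f_+(-\lambda)$, where $0\le f_+\le CM$ is supported in $\lambda\ge2-2M^2$. Conjugation by $(-1)^n$ turns $L(a,v)$ into $-L(a,-v)$, so it suffices to treat $f_+$. With $K=M^2+\|x\|_\infty$,

$$0\le f_+(L)\le CMK(2+4K-L)^{-1}\le CMK(2+K-L_0)^{-1}.$$

The last resolvent has diagonal $O(K^{-1/2})$. Hence $\|\mathcal Tx\|_\infty\le CM(M^2+\|x\|_\infty)^{1/2}$. After at most $|\log M|$ iterations the sup norm is $O(M^2)$, and it remains so.

Now suppose $\|\nabla^ix\|_\infty\le CM^{2+i}$ for $0\le i\le k$. Let $\Psi_n=f_+(L)^{1/2}\mathbf e_n\in\ell^2(\mathbb Z)$, where $\mathbf e_n$ is the $n$-th basis vector. These vectors have norm $O(M)$ and lie in a spectral subspace on which $L-2=O(M^2)$. They satisfy

$$\Psi_{n+1}-2\Psi_n+\Psi_{n-1}=(L-2)\Psi_n-(a_n-1)\Psi_{n+1}-(a_{n-1}-1)\Psi_{n-1}-v_n\Psi_n.$$

Thus $\nabla^2\Psi=O(M^3)$, and $\nabla\Psi=O(M^2)$ by interpolation. Taking further differences gives $\nabla^i\Psi=O(M^{1+i})$ for $i\le k+2$. Since $f_+(L)_{nn'}=\langle\Psi_n,\Psi_{n'}\rangle$, Eq. (11) shows that $\mathcal Tx$ obeys the assumed bounds for $i\le k+2$. A further $k_0$ iterations complete the proof. ∎

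We call $x$ *$M$-slow* if

$$\|x\|_\infty\le M^2/40,\qquad\|\nabla^kx\|_\infty\le CM^2(\sigma M)^k\quad(1\le k\le k_0).$$

**Lemma 4.** *If $x$ is $M$-slow, then $\mathcal R_M(x)\le\epsilon^{100}$. It is enough to assume $\|x\|_\infty\le M^2/20$ and the bounds for $k<k_0$.*

*Proof.* We have $f=\bar f$ on the spectrum of $L$. By (9), it suffices to show $\gamma(E)\le C\sigma^{k_0-1}$ for $|E|\le2-M^2$. Put $s=\sqrt{4-E^2}\ge M$. We construct a periodic sequence $\zeta_n$, approximating $\psi_{n+1}/\psi_n$, for which

$$\mathrm{err}_n=a_n\zeta_n+a_{n-1}/\zeta_{n-1}+v_n-E$$

is small. Write $w=O_j(\kappa)$ if $\|\nabla^iw\|_\infty\le C\kappa(\sigma M)^i$ for $i\le k_0-1-j$.

Start from $\zeta^0_n=e^{i\vartheta_n}$, where $2a_n\cos\vartheta_n=E-v_n$. Then $\sin\vartheta_n$ is comparable to $s$, and $\nabla\zeta^0=O_1(s\sigma M)$. So $\mathrm{err}=O_1(s^2\sigma)$.

Suppose $\zeta-\zeta^0=O_j(s\sigma)$ and $\mathrm{err}=O_j(s^2\sigma^j)$. Add to $\zeta$ the correction

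$$d_n=-\frac{\mathrm{err}_n}{a_n(1-(\zeta_n^0)^{-2})}=O_j(s\sigma^j).$$

The new error is

$$\frac{a_nd_n}{(\zeta_n^0)^2}-\frac{a_{n-1}d_{n-1}}{\zeta_{n-1}(\zeta_{n-1}+d_{n-1})}=O_{j+1}(s^2\sigma^{j+1}).$$

We stop when the error is $O(s^2\sigma^{k_0-1})$.

The matrix $Q_n$ with columns $(\zeta_n,1)$ and $(\bar\zeta_n,1)$ has inverse of size $O(1/s)$. The transfer matrix $T_n$ of $L\psi=E\psi$ therefore satisfies

$$Q_n^{-1}T_nQ_{n-1}=\mathrm{diag}(\zeta_{n-1},\bar\zeta_{n-1})+O(\sigma^{k_0-1}).$$

The norm of this matrix is at most $|\det|^{1/2}(1+C\sigma^{k_0-1})$. The determinants multiply to one over a period, which gives the claim. ∎

We also need to control the dependence of $h(L)$ on $x$. Let $\mathcal C$ be the convex set of all $x'+x''$ with $\|x'\|_\infty\le N^2$ and $\|x''\|\le N^{3/2}$.

**Lemma 5.** *Let $h$ be smooth with Lipschitz constant $[h]$, and constant on $\lambda\le2-2N^2$ or on $\lambda\ge-2+2N^2$. Let $x\in\mathcal C$. Let $w$ be diagonal and $U$ tridiagonal, both periodic and real symmetric, and let $|\cdot|_2$ be the $\ell^2$ norm of their entries. Then*

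$$|\mathrm{Tr}(w\,Dh(L)[U])|\le C[h]\,N\,|w|_2\,|U|_2.\tag{12}$$

*If one of the two matrices is $\mathrm{diag}(\nabla u)$, its norm may be replaced by $N\|u\|$. In particular, for $x,\tilde x\in\mathcal C$, the sequence $d_n=h(L(x))_{nn}-h(L(\tilde x))_{nn}$ obeys*

$$\|d\|\le C[h]N\|x-\tilde x\|,\qquad\|\nabla d\|\le C[h]N^2\|x-\tilde x\|.\tag{13}$$

*Proof.* By symmetry we consider the upper edge. For each Bloch matrix,

$$\|\psi\|_\infty^2\le\|\psi\|^2/\Lambda+2\|\psi\|\langle\psi,(2-L_0)\psi\rangle^{1/2}.$$

Together with Hölder's inequality, this gives

$$|\langle\psi,(L-L_0)\psi\rangle|\le\tfrac12\langle\psi,(2-L_0)\psi\rangle+CN^2\|\psi\|^2.$$

Thus $G=(2+K-L)^{-1}\le2G_0=2(2+K-L_0)^{-1}$ for a suitable $K=CN^2$.

For eigenvalues $\lambda>\lambda'$, we have $|h(\lambda)-h(\lambda')|\le[h]\min(\lambda-\lambda',2K)$, and the difference vanishes unless $\lambda>2-K$. Hence

$$\Big|\frac{h(\lambda)-h(\lambda')}{\lambda-\lambda'}\Big|\le\frac{8K^2[h]}{(2+K-\lambda)(2+K-\lambda')}.$$

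Expand the trace in eigenvectors and apply the Cauchy-Schwarz inequality. The left side of (12) is then at most

$$CK^2[h]\,(\mathrm{Tr}\,G_0wG_0w)^{1/2}(\mathrm{Tr}\,G_0UG_0U)^{1/2}.$$

The kernel of $G_0$ is $G_0(n)=e^{-\kappa|n|}/(2\sinh\kappa)$, with $\kappa$ comparable to $N$. Its square has $\ell^1$ norm $O(N^{-3})$, and the second difference of its square has $\ell^1$ norm $O(N^{-1})$. This proves (12) and its variant. Integration along the segment from $\tilde x$ to $x$ and duality give (13). ∎

## 5. Long-Time Bounds

We use a continuity argument. Assume that on an interval $[0,t_1]\subset[0,t_*]$,

$$x(t)=x'+x'',\qquad\|\nabla^kx'\|_\infty\le N^{2+k}\ \ (0\le k\le k_0),\qquad\|x''\|\le N^{3/2}.\tag{B}$$

This holds with room to spare at $t=0$, as one sees by smoothing the steps over $1/\epsilon$ sites. Put $b(t)=N^2+\|x(t)\|_\infty$. The $\ell^2$ bound alone allows $b$ to be as large as $N^{3/2}$, but dispersion makes it much smaller on average.

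**Lemma 6.** *Under* (B), $\int_0^{t_1}b^2\,dt\le C\mu_0^4\,t_*$.

*Proof.* Let $P_\mu$ be smooth dyadic projections to wavenumbers $|k|\sim\mu$, and let $\mu\ge\mu_0$. The dispersion relation $\omega=2\sin(k/2)$, $0<k<2\pi$, has $|\omega''|=\omega/4$. By van der Corput's lemma, the projected linear propagator on $\mathbb Z$ has kernel $O((\mu|t|)^{-1/2})$. For $|t|\le t_*$ and $|n|\ge2t_*$ the kernel is $O(\mu^{-1}n^{-2})$, so the same decay holds on the ring. The $TT^*$ argument then bounds the propagator from $\ell^2$ to $L^4_t\ell^\infty$ by $C\mu^{-1/4}$.

Smooth functions of $x'$ have projections of size $O(\epsilon^{100})$, since $(N/\mu_0)^{k_0}\le\epsilon^{200}$. Therefore

$$\|P_\mu(y,v)\|\le CN^{3/2},\qquad\|P_\mu\nabla(F(y)-y)\|\le C\mu\,b\,N^{3/2}.$$

Let $\beta^4=t_*^{-1}\int_0^{t_1}b^4\,dt$. Divide $[0,t_1]$ into at most $1+\mu\beta t_*$ intervals, on each of which $\mu\int b\,dt\le1$. Duhamel's formula on each interval gives

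$$\int_0^{t_1}\|P_\mu(y,v)\|_\infty^4\,dt\le CN^6(\mu^{-1}+\beta t_*).$$

The wavenumbers below $\mu_0$ contribute at most $CN^2+C\mu_0^{1/2}N^{3/2}\le C\mu_0^2$ to the sup norm. Summing over $\mu$, and using $1/(\mu_0t_*)\le\epsilon^2$, we find

$$\beta\le C\mu_0^2+C|\log\epsilon|\,N^{3/2}(\beta+\epsilon^2)^{1/4}.$$

Hence $\beta\le C\mu_0^2$, and the claim follows by Cauchy-Schwarz. ∎

The next lemma is the key estimate. It shows that the non-integrable drift of $\mathcal R_M$ is quadratic in the distance from slow configurations.

**Lemma 7.** *Assume* (B)*. Suppose that for each $t\le t_1$ there is an $M$-slow $x^1$ with $\|x(t)-x^1\|\le\rho$, where $\epsilon^{3/2}\le\rho\le1$. Then*

$$\mathcal R_M(x(t))\le C\epsilon^{3-\theta}+C\epsilon^{\eta/2}\rho^2\qquad(t\le t_1).$$

*Proof.* Smoothing the initial steps over $1/(\sigma\epsilon)$ sites gives a configuration at squared distance $O(\epsilon^{3-\theta})$ from $x(0)$. It has the derivative bounds of an $M$-slow configuration. It also has the amplitude bound, provided $M\ge10\epsilon$; this is the only case we use, and we assume it. By Lemma 4 and (10), $\mathcal R_M(x(0))\le C\epsilon^{3-\theta}$.

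Let $g=f'(L)_{nn}$ and $r=\partial_v\mathcal R_M=v-g$. By (8),

$$\frac{d}{dt}\mathcal R_M=\langle\nabla r,R(y)\rangle=\langle\nabla r,R(y^1)\rangle+\langle\nabla r,R(y)-R(y^1)\rangle.\tag{14}$$

*The first term.* It equals $\langle r,h\rangle$, where $h_n=R(y^1_{n-1})-R(y^1_n)$. We have $\|\nabla^kh\|_\infty\le CM^6(\sigma M)^{k+1}$ for $k<k_0$. So Lemma 4 applies to $x^1+sM^{-5}(0,h)$ for $|s|\le1$. By (10),

$$\varphi(s):=\mathcal R_M\big(x+sM^{-5}(0,h)\big)\in[0,C\rho^2].$$

Let $U=M^{-5}\mathrm{diag}(h)$, whose operator norm is at most $M^2$. The Fourier representation of $f''$ bounds the operator norm of $\partial_s^{\,j}f'(L+sU)$ by $C_jM^{2j}M^{1-2j}$ for $j\ge1$. Since $P$ is quadratic in $v$, this gives $|\varphi^{(k)}|\le C_k\Lambda$ for $k\ge3$. The Landau-Kolmogorov inequality with $k\ge8/\delta$ yields

$$|\varphi'(0)|\le C\rho^2(\Lambda/\rho^2)^{1/k}\le C\epsilon^{-\delta}\rho^2.$$

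The first term of (14) is $M^5\varphi'(0)=O(\epsilon^{5-6\delta}\rho^2)$.

*The second term.* Split $y=y^\flat+y^\sharp$ and $v=v^\flat+v^\sharp$ into low and high wavenumbers, with a smooth cutoff at $\mu_0$. The high part of $x^1$ is negligible. Hence $y^\sharp$, $v^\sharp$, $y^\flat-y^1$ and $v^\flat-v^1$ are $O(\rho)$ in $\ell^2$. Applying $\nabla$ to either of the last two gives $O(\mu_0\rho)$. Now

$$r=v^\sharp+(v^\flat-v^1)-\big(g(x)-g(x^1)\big)+r(x^1).$$

Here $\|r(x^1)\|\le C\epsilon^{50}$, by Lemma 4 and (10). Eq. (13), applied to the two halves of $f'$, gives

$$\|\nabla(g(x)-g(x^1))\|\le CM^{-1}N^2\rho\le C\mu_0\rho.$$

Since $\|R(y)-R(y^1)\|\le Cb^2\rho$, we may replace $r$ by $v^\sharp$ at a cost $O(\mu_0b^2\rho^2)$. We also have $\|\nabla(R(y^\flat)-R(y^1))\|\le C\mu_0b^2\rho$. After summation by parts, we may therefore replace $y^1$ by $y^\flat$ at the same cost.

What remains is almost a time derivative. Put

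$$\mathcal V=\sum_n\int_{y_n^\flat}^{y_n}\big(R(s)-R(y_n^\flat)\big)\,ds.$$

Using $\dot y^\sharp=-\nabla v^\sharp$, we obtain

$$\langle\nabla v^\sharp,R(y)-R(y^\flat)\rangle=-\dot{\mathcal V}+\big\langle\dot y^\flat,\,R(y)-R(y^\flat)-R'(y^\flat)y^\sharp\big\rangle.$$

The last term is $O(\mu_0b^2\rho^2)$, because $\|\dot y^\flat\|_\infty\le C\mu_0b$. Also $|\mathcal V|\le Cb^2\rho^2\le C\epsilon\rho^2$.

Integrating (14) and using Lemma 6, the change of $\mathcal R_M$ is at most

$$C\big(\epsilon^{5-6\delta}t_*+\mu_0^5t_*+\epsilon\big)\rho^2\le C\epsilon^{\eta/2}\rho^2.\qquad∎$$

**Proposition 8.** *Property* (B) *holds on $[0,t_*]$. Moreover, at each such time there is $x'$ with*

$$\|\nabla^kx'\|_\infty\le C\epsilon^{2+k}\quad(0\le k\le k_0),\qquad\|x-x'\|^2\le C\epsilon^{\eta/3}\mathcal E_*.\tag{15}$$

*Proof.* Assume (B) on $[0,t_1]$. Let $M_j=10\,\epsilon\,\sigma^{1-j}$ for $1\le j\le j_*$, so that $M_j\le10\,\epsilon^{1-\delta/2}\ll N$. The background $(\bar y,\bar v)$ is $M_1$-slow. By Lemma 2 it lies within $\rho_0$ of $x(t)$, where $\rho_0^2=C\mathcal E_*$.

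Suppose $x(t)$ is always within $\rho_{j-1}$ of an $M_j$-slow configuration. Lemmas 7 and 3 then give $x^{(j)}(t)$ with

$$\|\nabla^kx^{(j)}\|_\infty\le CM_j^{2+k},\qquad\|x-x^{(j)}\|^2\le\rho_j^2:=\epsilon^{3-2\theta}+\epsilon^{\eta/3}\rho_{j-1}^2.$$

This configuration is $M_{j+1}$-slow, so the step can be repeated.

After $j_*$ steps, $\rho_{j_*}^2\le3\epsilon^{3-2\theta}\ll N^3$. Thus (B) holds on $[0,t_1]$ with strictly better bounds, and by continuity it extends to $[0,t_*]$. The first step gives (15), since $\mathcal E_*\ge\epsilon^{3-\eta}/24$. ∎

## 6. Modulation Equations

With $x'$ as in (15), define right- and left-moving fields of the variable $X=\epsilon n$ by

$$y'+v'=\epsilon^2\big(Y-\tfrac12\big),\qquad y'-v'=\epsilon^2\big(Z+\tfrac12\big).$$

After interpolation, all translates of $(Y,Z)$ lie in a fixed compact subset of $C^2_{\rm loc}$, and they are uniformly bounded with their derivatives. Introduce the slow variables $\tau=t/t_*$ and $\xi=(n-t)/W$. To each $(\xi,\tau)$ attach the profile $(Y,Z)(\epsilon n+\cdot)$.

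Along a subsequence, these profiles generate Young measures $\mathbb P_{\xi,\tau}$, both in space-time and on the line $\tau=1$. The measures are translation invariant because $\epsilon W\to\infty$. We write $\mathbb E$ for their expectation, with fields evaluated at $X=0$. Below, "each $\tau$" means almost every $\tau\in(0,1)$ together with $\tau=1$.

By (15), $x$ and $x'$ agree in mean square on this scale. Lemma 2 therefore gives

$$\int_0^1\!\!\int\mathbb E(Y-\bar Y(\xi))^2\,d\xi\,d\tau<\infty,\qquad Z=0\ \text{ almost surely for a.e. }(\xi,\tau).\tag{16}$$

Let $H=-\partial_X^2-Y$. For a continuous function $\psi(E)$ that vanishes for large $E$, define

$$n_\psi=\mathbb E\,\psi(H)(0,0),\qquad j_\psi=-\mathbb E\big[12\,(H\psi(H))(0,0)+6Y\psi(H)(0,0)\big].$$

**Lemma 9.** *The laws*

$$\partial_\tau\mathbb EY+3\partial_\xi\mathbb EY^2=0,\qquad\partial_\tau n_\psi+\partial_\xi j_\psi=0\tag{17}$$

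*hold weakly in $\xi$, integrated from $0$ to each $\tau$. The initial values are those of the constant potentials $1$ for $\xi<0$ and $0$ for $\xi>0$.*

*Proof.* Let $w(n)=\chi((n-t)/W)$ with $\chi\in C_c^\infty$. Summation by parts gives

$$\frac d{dt}\sum\big[w(n+\tfrac12)y_n+w(n)v_n\big]=\sum w'(n+\tfrac12)\big(F(y_n)-y_n\big)+O(\epsilon^2W^{-2}).$$

Divide by $\epsilon^2W$ and integrate in time. The error is $O(t_*W^{-3})=O((\epsilon W)^{-2})$. Since $F(y)-y\sim y^2/2$ and $y'=\epsilon^2(Y+Z)/2$, the first law follows.

For the second law, take $\psi\in C_c^\infty$ and set

$$h(\lambda)=\epsilon^{-1}\psi\big((2-\tfrac12\epsilon^2-\lambda)/\epsilon^2\big),\qquad[h]\le C\epsilon^{-3}.$$

The operator $H^\epsilon=(2-\frac12\epsilon^2-L(x'))/\epsilon^2$ is a finite difference approximation of $H$. For large $\kappa$, the Neumann series around the free resolvent converges with uniformly exponentially decaying kernels. Hence the kernels of $(H^\epsilon+\kappa^2)^{-j}$, divided by $\epsilon$, converge to those of $(H+\kappa^2)^{-j}$ for every $j\ge1$. The convergence is uniform over our compact set, and the limits are continuous in $Y$.

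Polynomial approximation of $(E+\kappa^2)\psi(E)$ in the variable $(E+\kappa^2)^{-1}$ then gives $h(L(x'))_{nn}-\psi(H)(\epsilon n,\epsilon n)\to0$ uniformly. We may replace $x'$ by $x$ in mean square, since (13) and (15) give

$$W^{-1}\|h(L(x))_{nn}-h(L(x'))_{nn}\|^2\le C\epsilon^{\eta/3-2\delta}\to0.$$

Now put $J_n=a_nh(L)_{n,n+1}$. Then

$$[B,h(L)]_{nn}=J_{n-1}-J_n,\qquad J_{n-1}+J_n=[(L-v_n)h(L)]_{nn}.$$

The sum of $|J_n|$ over the support of $w$ is $O(W)$, by comparison with a nonnegative test function that dominates $|\psi|$. Therefore (8) gives

$$\frac d{dt}\sum w\,h(L)_{nn}=\frac12\sum w'\,[(L-2-v_n)h(L)]_{nn}+O(W^{-2})+\mathrm{Tr}\big(w\,Dh(L)[\mathrm{diag}(R_{n-1}-R_n)]\big).$$

Divide by $W$ and integrate in time. The first term produces the flux $j_\psi$, because $\frac12+v'/\epsilon^2=(Y-Z)/2$ and $Z=0$.

In the last term, write $R(y)=(R(y)-R(\bar y))+R(\bar y)$. We have

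$$\|R(y)-R(\bar y)\|\le Cb^2\mathcal E_*^{1/2},\qquad\|\nabla R(\bar y)\|\le C\epsilon^6W^{-1/2}.$$

By Lemmas 5 and 6, its total contribution is at most

$$C\mu_0\int_0^{t_*}b^2\,dt+C\epsilon N\le C\epsilon^{\eta/2}.$$

Finally, the limiting potentials are uniformly bounded. The law thus extends to the stated class of $\psi$ by uniform approximation. ∎

## 7. Identification of the Shock Wave

We recall some facts about a stationary potential $Y$ with bounded derivatives [26–28]. Averages over ergodic components are understood. Let $\gamma(E)\ge0$ now denote the Lyapunov exponent of $H$. Let $\nu$ be its density of states on $E=-\kappa^2<0$, regarded as a measure in $\kappa>0$.

The function $\gamma(-k^2)-\mathrm{Re}\,k$ is bounded and subharmonic for $\mathrm{Re}\,k>0$. By the Thouless formula, its Riesz measure is $\nu$. The Poisson-Jensen formula gives, for $k>0$,

$$\gamma(-k^2)=k+\int\log\Big|\frac{k-\kappa}{k+\kappa}\Big|\,d\nu(\kappa)+\frac{2k}\pi\int_0^\infty\frac{\gamma(s^2)}{k^2+s^2}\,ds.\tag{18}$$

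The Riccati equation gives, as $k\to\infty$,

$$\gamma(-k^2)=k-\frac{\mathbb EY}{2k}-\frac{\mathbb EY^2}{8k^3}+o(k^{-3}).$$

Comparing the two expressions,

$$4\int\kappa\,d\nu-\mathbb EY=\frac4\pi\int_0^\infty\gamma(s^2)\,ds\ge0.\tag{19}$$

If this quantity vanishes, the next order gives $\mathbb EY^2=\frac{16}3\int\kappa^3d\nu$.

Finally, Kotani's theorem [27] states that an ergodic potential is almost surely reflectionless almost everywhere on $\{\gamma=0\}$. A potential that has spectrum $\Sigma_m$ and is reflectionless there is a translate of $Y_m$ [28]. This includes the constant case $m=0$.

Call a stationary law *admissible* if $H\ge-1$ almost surely and (19) vanishes.

**Lemma 10.** *For each $\tau$ and a.e. $\xi$, the law of $Y$ under $\mathbb P_{\xi,\tau}$ is admissible.*

*Proof.* By (16), stationarity and compactness, every flux in (17) approaches its value at the constant state as $\xi\to\pm\infty$. More precisely, the mean absolute deviation over $0<\tau<1$ and $\Xi\le\pm\xi\le2\Xi$ tends to zero as $\Xi\to\infty$.

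Consider a nonnegative conserved density that vanishes initially and whose flux vanishes at both constant states. Testing with a cutoff $\chi(\xi/\Xi)$ shows that it vanishes identically. Apply this first to $n_\psi$, with $\psi\ge0$ supported in $E<-1$. This gives $H\ge-1$.

Next apply it to the density (19). At $Y\equiv0$ the density and flux vanish. At $Y\equiv1$ we have $d\nu=\kappa\,d\kappa/(\pi\sqrt{1-\kappa^2})$, so the moments of order $1,3,5$ are $\frac14,\frac3{16},\frac5{32}$. The density is then zero, and the flux is

$$4\int\kappa(12\kappa^2-6)\,d\nu-3=0.\qquad∎$$

In particular $\mathbb EY^2=\frac{16}3\int\kappa^3d\nu$ is a conserved density. Its flux is $0$ at $Y\equiv0$ and $4$ at $Y\equiv1$, in agreement with (4).

The KdV equation conserves the Galilean moment $\int(XY-3TY^2)\,dX$. The next lemma says that the Gurevich-Pitaevskii wave minimizes its density at every point.

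**Lemma 11.** *Let $\xi\ne4$. Among admissible laws, $\xi\,\mathbb EY-3\,\mathbb EY^2$ is minimal exactly when $Y$ is almost surely a translate of $Y^\xi$.*

*Proof.* For an admissible law,

$$\xi\,\mathbb EY-3\,\mathbb EY^2=4\int(\xi\kappa-4\kappa^3)\,d\nu,$$

and $\nu$ is carried by $(0,1]$. If $\xi>4$, the integrand is positive. The minimum then requires $\nu=0$, that is, $Y=0$.

For $\xi<4$, let $m=m(\xi)$, with $m=0$ if $\xi\le-6$. Put $\beta=-\xi-6(1-m)$. In the right half-plane cut along $[\sqrt m,1]$, define

$$\Phi(k)=\int_0^k(12s^2+\beta)\sqrt{\frac{s^2-m}{s^2-1}}\,ds.$$

For $m>0$, the integrals of $1$ and of $s^2$ against the square root over $(0,\sqrt m)$ are

$$\mathsf E-(1-m)\mathsf K\qquad\text{and}\qquad\tfrac13\big[(2-m)\mathsf E-2(1-m)\mathsf K\big].$$

Thus relation (3) says precisely that $\Phi(\sqrt m)=0$. It follows that $12s^2+\beta$ changes sign inside $(0,\sqrt m)$ and is positive on the cut. For $m=0$, positivity on the cut follows from $\beta\ge0$.

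Consequently $u=-\mathrm{Re}\,\Phi$ is single valued, positive on $(0,\sqrt m)$, and zero on the cut and on the imaginary axis. Our choice of $\beta$ gives $\Phi'=12k^2-\xi+O(k^{-2})$ at infinity. Green's formula in the half-plane yields, for $0<k\le1$,

$$\xi k-4k^3=u(k)+\int\log\Big|\frac{k-\kappa}{k+\kappa}\Big|\,d\mathfrak m(\kappa),$$

where

$$d\mathfrak m=\frac{12\kappa^2+\beta}\pi\sqrt{\frac{\kappa^2-m}{1-\kappa^2}}\,d\kappa>0\qquad\text{on }(\sqrt m,1).$$

Integrate against $\nu$ and use (18), whose last term vanishes:

$$\tfrac14\big(\xi\,\mathbb EY-3\,\mathbb EY^2\big)+\int\kappa\,d\mathfrak m=\int u\,d\nu+\int\gamma(-\kappa^2)\,d\mathfrak m(\kappa)\ \ge0.$$

Equality holds exactly when there is no spectrum in $(-m,0)$ and $\gamma=0$ almost everywhere on $[-1,-m]$. By the facts recalled above, this characterizes the translates of $Y_m$. ∎

*Proof of Theorem 1.* Let $D_1=\mathbb EY-\langle Y\rangle$ and $D_2=\mathbb EY^2-\langle Y^2\rangle$, with averages as in (4). These vanish initially and satisfy

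$$\partial_\tau D_1+3\partial_\xi D_2=0,\qquad\partial_\tau D_2+\partial_\xi D_3=0.$$

The flux difference $D_3$ tends to zero at infinity, in the averaged sense used in Lemma 10. By Lemmas 10 and 11, applied at $\xi/\tau$,

$$Q=\xi D_1-3\tau D_2\ge0.$$

For a cutoff $\chi_\Xi=\chi(\xi/\Xi)$ equal to one on $[-\Xi,\Xi]$, the two laws give

$$\int\chi_\Xi\,Q(\xi,\tau)\,d\xi=3\int_0^\tau\!\!\int\chi_\Xi'\,\big(\xi D_2-\tau'D_3\big)\,d\xi\,d\tau'.\tag{20}$$

We check that $D_2$ is integrable in space-time. For $\xi>4$ this is (16). For $\xi<-6$ we have $D_2=\mathbb E(Y-1)^2+2D_1$. There $D_1\le0$, as one sees by testing $H\ge-1$ on wide plateaus. Test the first law with cutoffs supported in $\xi<-6$ that have total variation $2$. Since $D_2$ is bounded, this bounds the integral of $-D_1$ over $\xi<-7$, uniformly in $\tau$.

So the right side of (20) tends to zero as $\Xi\to\infty$, and $Q=0$. By Lemma 11, for each $\tau$ and a.e. $\xi$, the field $Y$ is almost surely a translate of $Y^{\xi/\tau}$.

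It remains to exclude left-moving waves at the final time and energy far from the shock. We return to the infinite chain and integrate (6). The two fronts contribute equally, and their initial overlap lasts a time $O(W)=o(t_*)$. At the right front, $\bar y=\epsilon^2\bar Y/2$. By (16), both $z$ and $q$ equal $\epsilon^2(Y-\bar Y)/2$ there, in space-time mean square. Thus (7) gives

$$\lim\frac{\mathcal E(t_*)}{\mathcal E_*}=\frac12\int(Y^0-\bar Y)^2d\xi-3\int_0^1\!\!\int\bar Y'\big(\langle Y^2\rangle-\bar Y^2\big)\,d\xi\,d\tau=\frac12\int\big\langle(Y-\bar Y)^2\big\rangle\Big|_{\tau=1}d\xi.$$

The second equality follows from (4).

On the other hand, the two windows $|n\mp t_*|\le7W$ alone contribute

$$\frac12\int_{-7}^7\Big[\big\langle(Y-\bar Y)^2\big\rangle+\mathbb EZ^2\Big]_{\tau=1}d\xi$$

to this limit. Hence $Z=0$ at $\tau=1$, and the relative energy outside the windows is $o(\mathcal E_*)$. Outside the windows, the background coincides with the constant states in the theorem.

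Inside the right window, consider the $L^2(-2\ell-1,2\ell+1)$ distance from the local profile $(Y,Z)$ to the translates of $(Y^\xi,0)$. This is a bounded function of $\xi$ and the profile, continuous away from $\xi=4$. It vanishes almost surely under the limit measure. Its mean square over the window therefore tends to zero.

Each cell is contained in such an interval centered at any of its sites. Choosing the best phase in each cell and using (15), the error in the window is $o(\mathcal E_*)$. Since $\mathcal E_*=\frac83c^3t_*$, the theorem follows. ∎

## 8. Summary and Future Directions

We have shown that the modulated cnoidal wave proposed in [1, 2] describes the weak DSW of a precompressed granular crystal, for any exponent $p>1$, up to times $c^{-5/2+\eta}$. The chain is not assumed to be integrable, and the step is not smoothed. The proof does not follow a particular KdV or Toda trajectory, which is why it avoids the exponential error growth of a direct comparison.

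The theorem gives no convergence rate and does not determine the phase. It is also a mean-square statement, so it does not locate the first crest. Progress on these points would be needed to test the second-order terms of the Toda prediction.

The time $c^{-5/2}$ is natural for our method. The part of the force that the Toda lattice misses has gradient of order $c^{7/2}$, and over this time it accumulates to the size of the wave. We do not claim that the description fails there. The normal forms of [18] suggest that it may last longer.

Finally, the argument relies on precompression. The sonic vacuum has no nearby integrable model of the kind used here, and a rigorous description of its DSW remains open.
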